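\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Sc}{\mathbb{S}^1}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Orb}{\mathop{\mathrm{Orb}}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Invariant sets of smooth random dynamical systems in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take finitely many $C^2$ maps of a circle or of a compact interval, without critical points, and iterate them at random. We prove that every measurable set which the trajectories cannot leave is approximated in Lebesgue measure by open sets, and by compact sets, with the same property. No symmetry, minimality, expansion or contraction is assumed, and it is enough that the second derivatives be in $L^q$ for some $q>1$. Consequently, up to null sets, the random trajectories can hit any set that they can approach, and an ergodic stationary measure is either singular or equivalent to the Lebesgue measure on its support. For codimension one foliations of closed manifolds we identify the ergodic decomposition with the decomposition according to leaf closures. In particular, one dense leaf implies ergodicity.
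\end{abstract}

\section{Introduction.}

A random dynamical system (RDS) on a space $X$ consists of maps $f_1,\dots,f_k\colon X\to X$ and of positive probabilities $p_1,\dots,p_k$. A trajectory is produced by applying independently chosen maps one after another. Here $X$ is the circle or the interval $[0,1]$, and the latter can be viewed as the real line with its two ends added.

The topological side of the theory is well developed. Deroin, Kleptsyn, Navas and Parwani~\cite{DKNP} treated symmetric systems on the line. Gordenko~\cite{Gor} removed the symmetry assumption by studying a system together with the inverse one, and obtained four classes of behaviour. See also Brofferio, Buraczewski, Szarek~\cite{BBS} for uniqueness of stationary measures, and Malicet~\cite{Mal} and He, Jiao, Xu~\cite{HJX} for the circle. Such results describe which \emph{open} sets the trajectories visit. For smooth maps one would also like to know which sets of \emph{positive Lebesgue measure} they can visit. Equivalently, one asks for a description of the measurable sets $A$ with $f_j(A)\subset A$ for all $j$. We call such sets \emph{invariant}.

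For non-symmetric systems, answers are known under hyperbolicity assumptions. Barrientos, Fakhari, Malicet and Sarizadeh~\cite{BFMS} proved that expanding minimal semigroup actions are ergodic. For contracting similarities, an absolutely continuous stationary measure is equivalent to the Lebesgue measure on its support, by Mauldin, Simon~\cite{MS} and Peres, Schlag, Solomyak~\cite{PSS}.

In the symmetric case, that is, for groups and foliations, the work has concentrated on minimal sets. Ghys, Sullivan and Hector asked whether minimal $C^2$ actions are ergodic and whether exceptional minimal sets are null (see~\cite[Questions 14 and 17]{Nav}). Katok~\cite{KH} and Herman~\cite{Her} proved ergodicity for one diffeomorphism. Further cases were obtained by Sullivan's expansion method~\cite{Sul} and its refinement in~\cite{DKN1}, for Markov minimal sets in~\cite{CC}, for classes of analytic groups in~\cite{DKN2,FK,Alv}, and for Thompson's group in~\cite{Cz}. Deroin, Kleptsyn and Navas also raised the more general question of ergodicity for actions on the circle or on the interval that merely have a dense orbit~\cite[footnote to Conjecture 1.4]{DKN1}.

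Our purpose is to describe the invariant sets when neither symmetry nor minimality is available.

\subsection{Main results}

Fix $q\in(1,\infty)$. A map of $X$ into itself is \emph{admissible} if it is $C^1$, its derivative is absolutely continuous and does not vanish, and its second derivative belongs to $L^q$. This is the class used by Katznelson and Ornstein~\cite{KO}; it contains all $C^2$ maps without critical points. The maps need not be bijective. Lebesgue measure is denoted by $|\cdot|$, and ``null'' and ``almost every'' refer to it.

\begin{Th}\label{th:main}
Let $f_1,\dots,f_k$ be admissible maps of the circle or of $[0,1]$, and let $A$ be a measurable invariant set. Then for every $\eps>0$ there are a compact invariant set $K$ and an open invariant set $O$ such that
\[
|K\setminus A|=|A\setminus O|=0,\qquad |O\setminus K|<\eps .
\]
\end{Th}

Thus the Lebesgue measure detects no invariant structure beyond the topological one. This is false in class $C^1$, where minimal non-ergodic circle diffeomorphisms exist~\cite{OR}. It is also false for $C^\infty$ diffeomorphisms of the line with no control at infinity (Section~\ref{s:line}).

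Let $\Orb(x)$ be the set of all images of $x$ under compositions of the maps $f_j$, including $x$ itself. In probabilistic terms, Theorem~\ref{th:main} says that approaching a set and hitting it are almost always equivalent.

\begin{Th}\label{th:hit}
Consider an RDS with admissible maps. Every measurable set $E$ has a null subset $E_0$ with the following property: for almost every $x$ such that $\overline{\Orb(x)}$ meets $E\setminus E_0$, the trajectory of $x$ visits $E$ with positive probability.

In particular, if $\Lambda$ is a minimal closed invariant set and $E\subset\Lambda$ has positive measure, then $E$ is visited with positive probability from almost every point of $\Lambda$.
\end{Th}

The next result concerns stationary measures, finite or not. Such a measure $\nu$ is called \emph{ergodic} if for every invariant Borel set, either this set or its complement is $\nu$-null.

\begin{Th}\label{th:stat}
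For an RDS with admissible maps, every $\sigma$-finite ergodic stationary measure $\nu$ is either singular, or equivalent to the restriction of the Lebesgue measure to $\supp\nu$.
\end{Th}

For instance, take admissible increasing diffeomorphisms of $[0,1]$ that form, on $(0,1)\simeq\bbR$, a system of the fourth class of~\cite{Gor}: every point tends to each of the two ends with positive probability. Let $\phi_+(x)$ be the probability of tending to the right end. The inverse system has a unique stationary probability measure on $(0,1)$, and its distribution function is $\phi_+(x+0)$~\cite[Theorem 2 and Remark 3]{Gor}. Being unique, this measure is ergodic. So either $\phi_+'=0$ almost everywhere, or $\phi_+$ is absolutely continuous and $\phi_+'>0$ almost everywhere outside its intervals of constancy.

In the symmetric case more can be said. A codimension one foliation is \emph{admissible} if its transverse coordinate changes are locally of the above class; every $C^2$ foliation is. A \emph{saturated} set is a union of leaves, and we measure it by its trace on a fixed complete transversal.

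\begin{Th}\label{th:fol}
For an admissible codimension one foliation of a closed manifold the following statements hold.
\begin{enumerate}
\item\label{i:dec} Every measurable saturated set is approximated, as in Theorem~\ref{th:main}, by closed and by open saturated sets. Every measurable function that is constant on leaves agrees almost everywhere with a function that depends only on the closure of the leaf.
\item\label{i:bd} The boundary of every connected open saturated set is null.
\item\label{i:erg} For every leaf $L$, a measurable saturated subset of $\overline L$ has either zero or full measure in $\overline L$.
\end{enumerate}
In particular, a foliation with a dense leaf is ergodic, and so is a finitely generated group of admissible diffeomorphisms of the circle or of $[0,1]$ with a dense orbit.
\end{Th}

The last sentence answers the question from~\cite{DKN1} mentioned above. The questions about minimal sets correspond to the special cases of items~\ref{i:bd} and~\ref{i:erg} in which the closed set involved is minimal. Our method does not cover maps with break points or critical points, and it does not decide between the two alternatives of Theorem~\ref{th:stat}.

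\subsection{Plan of the paper}

We start from short intervals that $A$ nearly fills, and show that $A$ nearly fills the union of all their images. Each point of this union is reached along a chain that never returns to an interval it has already used. The distortion along such a chain may be unbounded. However, the density of $A$ can change only where it oscillates, and the total amount of oscillation along a non-returning chain is bounded.

Section~\ref{s:def} contains the notation and a local form of Theorem~\ref{th:main}. The bound on oscillations is proved in Section~\ref{s:osc} and applied to chains in Section~\ref{s:chains}. The local theorem is proved in Section~\ref{s:local}, and Theorems~\ref{th:main}--\ref{th:stat} are deduced in Section~\ref{s:rds}. Section~\ref{s:line} gives the example on the line, and Section~\ref{s:fol} deals with foliations.

\section{Definitions and notation.}\label{s:def}

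We write $\Sc=\bbR/\bbZ$, call its arcs intervals, and put $\alpha=1-1/q$. The letters $C$, $C_0$, $H$, $\kappa$ denote positive constants that depend only on $q$. The uncentred maximal function of $u$ on $\Sc$ is $Mu$. We use the classical inequalities
\[
\|Mu\|_q\le C\|u\|_q,\qquad |\{Mu>\tau\}|\le C\|u\|_1/\tau .
\]
A Borel measure $\nu$ is \emph{stationary} if $\nu=\sum_j p_j(f_j)_*\nu$.

A map $f\colon D\to\Sc$, defined on an open set $D\subset\Sc$, is \emph{admissible} if it is $C^1$, its derivative is locally absolutely continuous and does not vanish, and $f''\in L^q_{\mathrm{loc}}(D)$. Compositions and local inverses of admissible maps are admissible. All our results follow from the next statement.

\begin{Th}\label{th:local}
Let $f_j\colon D_j\to\Sc$, $j=1,\dots,k$, be admissible maps, and let $K_j\subset D_j$ be compact sets. Let $A\subset\Sc$ be a measurable set with $f_j(A\cap D_j)\subset A$ for all $j$. Then for every $\eps>0$ there is an open set $O$ such that
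\[
f_j(O\cap K_j)\subset O\quad\text{for all }j,\qquad |A\setminus O|=0,\qquad |O\setminus A|\le\eps .
\]
\end{Th}

Until the end of Section~\ref{s:local} the set $A$ is fixed, and $B=\Sc\setminus A$.

\begin{definition}
An open interval $T$ is \emph{$\lambda$-good} if $|B\cap I|\le\lambda|I|$ for every interval $I\subset T$ that shares an endpoint with $T$.
\end{definition}

Distortion will be measured in the hyperbolic metric of an interval, as in the usual cross-ratio technique (see~\cite[Chapter IV]{dMvS}). For $T=(a,b)$ put
\[
\rho_T(y)=\frac{(y-a)(b-y)}{b-a}.
\]
A \emph{pointed interval} $(T,x)$, where $x\in T$, has a \emph{radius} $\rho$, a \emph{coordinate} $t\colon T\to\bbR$, and two associated intervals:
\[
\rho=\rho_T(x),\qquad t(y)=\int_x^y\frac{du}{\rho_T(u)},
\]
\[
J=[x-\rho/4,\,x+\rho/4],\qquad Q=[x-2\rho,\,x+2\rho].
\]
The distance from $x$ to the nearest endpoint of $T$ lies between $\rho$ and $2\rho$. Hence $T$ contains $(x-\rho,x+\rho)$, while $Q$ contains that endpoint. Also $|Q|\le|T|$. Since $|\rho_T'|\le1$, the function $\log\rho_T$ is $1$-Lipschitz in the coordinate $t$, and so
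\begin{equation}\label{eq:coord}
e^{-|t(y)|}\rho\le\rho_T(y)\le e^{|t(y)|}\rho,\qquad |y-x|\le\bigl(e^{|t(y)|}-1\bigr)\rho .
\end{equation}
For a pointed interval $(T_i,x_i)$ these objects are denoted by $\rho_i,t_i,J_i,Q_i$.

\section{Oscillations of the density}\label{s:osc}

This section involves no dynamics. Its lemma belongs to the family of upcrossing inequalities, such as Doob's for martingales and Bishop's~\cite{Bis}. The feature we need is that the levels being crossed may move monotonically with the scale.

\begin{definition}
An \emph{$H$-bump} on a closed interval $J$ is a probability density $u$ on $\Sc$ that vanishes outside $J$ and satisfies
\[
|u(y)-u(y')|\le H|J|^{-1-\alpha}|y-y'|^\alpha\quad\text{for all }y,y'.
\]
In particular, $u\le H/|J|$.
\end{definition}

\begin{Lem}\label{l:osc}
Let $J_1,\dots,J_N$ be closed intervals such that
\begin{equation}\label{eq:lac}
l<i,\quad J_l\cap J_i\ne\emptyset\quad\Longrightarrow\quad |J_i|\ge3|J_l| .
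\end{equation}
Let $(\beta_i)$ and $(\beta_i')$ be non-decreasing sequences with $0\le\beta_i\le\beta_i'\le\beta$. Suppose that each $J_i$ carries $H$-bumps $u_i$ and $v_i$ with $\int_Bu_i\le\beta_i$ and $\int_Bv_i\ge\beta_i'$. Then
\[
\sum_i(\beta_i'-\beta_i)\,|J_i|\le CH\beta\,\Bigl|\bigcup_iJ_i\Bigr| .
\]
\end{Lem}

\begin{proof}
Put $E=\bigcup J_i$ and $\gamma_i=(\beta_i+\beta_i')/2$. We go through the intervals in order, and in each of them we cancel as much positive mass against negative mass as possible. Namely, define by induction
\[
R_i=(\one_B-\gamma_i)\one_E-\sum_{l<i}c_l,\qquad s_i=\min\Bigl(\int_{J_i}R_i^+,\ \int_{J_i}R_i^-\Bigr),
\]
\[
c_i=s_i\,\one_{J_i}\Bigl(\frac{R_i^+}{\int_{J_i}R_i^+}-\frac{R_i^-}{\int_{J_i}R_i^-}\Bigr),
\]
with $c_i=0$ if $s_i=0$. The positive and the negative parts of $c_i$ both have integral $s_i$, and
\[
\int(R_i-c_i)^-=\int R_i^--s_i .
\]
We have $\int R_1^-\le\gamma_1|E|$. Passing from $R_i-c_i$ to $R_{i+1}$ increases the integral of the negative part by at most $(\gamma_{i+1}-\gamma_i)|E|$. Therefore
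\begin{equation}\label{eq:budget}
\sum_i s_i\le\gamma_N|E|\le\beta|E| .
\end{equation}

If $s_i=\int_{J_i}R_i^+$, we integrate against $v_i$:
\[
\frac{\beta_i'-\beta_i}2\le\int(\one_B-\gamma_i)v_i=\int R_iv_i+\sum_{l<i}\int c_lv_i .
\]
The first term on the right is at most $Hs_i/|J_i|$, and $|\int c_lv_i|$ is at most $s_l$ times the oscillation of $v_i$ on $J_l$. If $s_i=\int_{J_i}R_i^-$, we argue in the same way with $\int(\gamma_i-\one_B)u_i$. In both cases
\begin{equation}\label{eq:one}
(\beta_i'-\beta_i)|J_i|\le2H\Bigl(s_i+\sum_{l<i,\ J_l\cap J_i\ne\emptyset}s_l\,\frac{|J_l|^\alpha}{|J_i|^\alpha}\Bigr).
\end{equation}

Fix $l$. A later interval that meets $J_l$ is longer than $J_l$, so it contains an endpoint of $J_l$. By~\eqref{eq:lac}, the $n$-th later interval containing a given endpoint has length at least $3^n|J_l|$. Hence, when we sum~\eqref{eq:one} over $i$, the coefficient of $s_l$ is at most $2H(1+2\sum_{n\ge1}3^{-n\alpha})$. It remains to apply~\eqref{eq:budget}.
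\end{proof}

\section{Properties of non-returning chains}\label{s:chains}

\begin{definition}\label{d:chain}
Let $W\in L^q(\Sc)$ be non-negative. A \emph{$W$-chain} is a sequence of pointed intervals $(T_0,x_0),\dots,(T_m,x_m)$ of length at most $1/4$, together with $C^1$ embeddings $g_i\colon T_i\cap Q_i\to T_{i+1}$, $0\le i<m$, such that:
\begin{enumerate}
\item[(a)] $x_i\notin T_l$ whenever $l<i$;
\item[(b)] $g_i(x_i)=x_{i+1}$, and $g_i$ sends points of $A$ to points of $A$;
\item[(c)] the function
\[
\sigma_i(y)=\log\frac{|g_i'(y)|\,\rho_{T_i}(y)}{\rho_{T_{i+1}}(g_i(y))}
\]
is locally absolutely continuous, satisfies $|\sigma_i'|\le W$ almost everywhere, and tends to $0$ at an endpoint of $T_i$ nearest to $x_i$.
\end{enumerate}
\end{definition}

The following estimate does not depend on the length of the chain.

\begin{pro}\label{p:chain}
There are $\kappa,C_0>0$ with the following property. If $\|W\|_q\le\kappa$ and the first interval $T_0$ of a $W$-chain is $\lambda$-good, then its last point $x_m$ lies in an open interval $I\subset T_m$ with $|B\cap I|\le C_0\lambda|I|$.
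\end{pro}

\begin{proof}
\emph{Step 1: one map.} Orient the intervals $T_i$ successively so that all the $g_i$ are increasing, and take the coordinates $t_i$ with respect to these orientations. Put
\[
w_i=\Bigl(\frac1{|Q_i|}\int_{Q_i}W^q\Bigr)^{1/q},\qquad\theta_i=|Q_i|\,w_i=8|J_i|\,w_i .
\]
Then $\theta_i\le\|W\|_q\le\kappa$, and we require $\kappa\le1/10$.

By~\eqref{eq:coord}, the set $\{|t_i|\le1\}$ is contained in $T_i\cap Q_i$. Hence the map $h_i=t_{i+1}\circ g_i\circ t_i^{-1}$ is defined on $[-1,1]$. It fixes $0$, and $\log h_i'=\sigma_i\circ t_i^{-1}$. On $[-1,1]$ the map $t_i^{-1}$ is Lipschitz with constant $e\rho_i\le|Q_i|$. So~(c) and H\"older's inequality give
\begin{equation}\label{eq:step}
|\log h_i'(t)|\le\theta_i,\qquad|\log h_i'(t)-\log h_i'(t')|\le\theta_i|t-t'|^\alpha
\end{equation}
for $t,t'\in[-1,1]$.

\smallskip
\emph{Step 2: blocks.} Choose $0=r_0<r_1<\dots<r_N\le m$, where $N\ge0$, such that
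\[
\frac1{10}\le\sum_{r_{n-1}\le i<r_n}\theta_i\le\frac15\quad(1\le n\le N),\qquad\sum_{r_N\le i<m}\theta_i<\frac1{10}.
\]
The segments $[r_{n-1},r_n]$ and $[r_N,m]$ are called blocks. Let $i\le l$ belong to one block. By~\eqref{eq:step} and induction on $l$, the composition $h=h_{l-1}\circ\dots\circ h_i$ is defined on $[-1/2,1/2]$ and satisfies there
\begin{equation}\label{eq:block}
h(0)=0,\qquad|\log h'|\le\tfrac15,\qquad|\log h'(t)-\log h'(t')|\le|t-t'|^\alpha .
\end{equation}

Fix once and for all a smooth probability density $\psi$ on $\bbR$ that is positive exactly on $(-1/6,1/6)$. Let $\pi_i$ be the measure on $T_i$ with density $\psi$ in the coordinate $t_i$, and put $b_i=\pi_i(B)$.

Let $i$ belong to a block $[r,r']$. Using the maps of the chain, push $\pi_r$ forward to $T_i$ and pull $\pi_{r'}$ back to $T_i$. Denote the Lebesgue densities of the resulting probability measures by $u_i$ and $v_i$. By~\eqref{eq:block}, both are supported in $\{|t_i|\le e^{1/5}/6\}$, which lies in $J_i$ by~\eqref{eq:coord}. In the coordinate $t_i$ the two measures have densities with bounded $C^\alpha$ norms. Since $t_i'=1/\rho_{T_i}$ and $\rho_{T_i}$ is $1$-Lipschitz, it follows that $u_i$ and $v_i$ are $H$-bumps on $J_i$ for some constant $H$. By~(b), preimages of points of $B$ lie in $B$. Therefore
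\begin{equation}\label{eq:levels}
\int_Bu_i\le b_r,\qquad\int_Bv_i\ge b_{r'} .
\end{equation}
Thus an increase of $b$ across a block shows up as an oscillation on \emph{every} interval of this block.

\smallskip
\emph{Step 3: summation.} The intervals $J_i$ satisfy~\eqref{eq:lac}. Indeed, if $l<i$ and $J_l$ meets $J_i$, then by~(a)
\[
\rho_l\le|x_i-x_l|\le(\rho_l+\rho_i)/4,
\]
so that $\rho_i\ge3\rho_l$.

Let $b_n^*=\max(b_{r_0},\dots,b_{r_n})$. Let $\mathcal I$ be the set of indices $i$ such that $r_{n-1}\le i<r_n$ for some $n$ with $b_n^*>b_{n-1}^*$. For such $i$ put $\beta_i=b_{n-1}^*$ and $\beta_i'=b_n^*=b_{r_n}$. Both sequences are non-decreasing. By~\eqref{eq:levels}, Lemma~\ref{l:osc} applies to any subfamily of $(J_i)_{i\in\mathcal I}$, with $\beta=b_N^*$.

Apply it to the subfamily where $w_i>\tau$. Since $J_i\subset Q_i$, the union of this subfamily is contained in $\{M(W^q)>\tau^q\}$. Integrating over $\tau$ and using $q>1$, we get
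\[
\sum_{i\in\mathcal I}(\beta_i'-\beta_i)|J_i|\,w_i\le Cb_N^*\int_0^\infty\min\Bigl(1,\frac{\|W\|_q^q}{\tau^q}\Bigr)d\tau\le C\kappa\,b_N^* .
\]
As $|J_i|w_i=\theta_i/8$, the left-hand side is at least $(b_N^*-b_0)/80$. For $\kappa$ small enough this gives
\[
b_{r_N}\le b_N^*\le2b_0 .
\]

\smallskip
\emph{Step 4: the two ends of the chain.} The interval $J_0$ is contained in a subinterval of $T_0$ of length at most $5|J_0|$ that shares an endpoint with $T_0$. As $T_0$ is $\lambda$-good, $b_0\le5H\lambda$.

Finally, push $\pi_{r_N}$ forward to $T_m$. The resulting measure gives $B$ a mass at most $b_{r_N}\le10H\lambda$. By~\eqref{eq:block} and~\eqref{eq:coord}, its density on $I=\{|t_m|<1/10\}$ is at least $1/(C|I|)$, because $e^{1/5}/10<1/6$. This proves the proposition.
\end{proof}

\section{Proof of Theorem~\ref{th:local}}\label{s:local}

If $B$ is null, take $O=\Sc$. Otherwise let $Z$ be the non-empty compact set of points all of whose neighbourhoods meet $B$ in positive measure. Then $|B\setminus Z|=0$. Each $f_j$ is a local diffeomorphism sending points of $A$ to points of $A$, so
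\begin{equation}\label{eq:Z}
x\in D_j,\quad f_j(x)\in Z\quad\Longrightarrow\quad x\in Z .
\end{equation}

For $0<\ell<1$ let $P_\ell$ be the set of points $x\in Z$ at which the continuous function
\begin{equation}\label{eq:sides}
\min\bigl(|B\cap[x-\ell/2,x]|,\ |B\cap[x,x+\ell/2]|\bigr)
\end{equation}
vanishes. Such a point is an endpoint of a component of $\Sc\setminus Z$ of length at least $\ell/2$. Hence each $P_\ell$ is finite, and $\bigcup_\ell P_\ell$ is countable.

Choose open sets $D_j'\supset K_j$ with $\overline{D_j'}\subset D_j$, whose boundaries are finite (possibly empty) and avoid $\bigcup_\ell P_\ell$. Fix $\ell_0\in(0,1)$ with $\ell_0\le\dist(K_j,\partial D_j')$ for all $j$. Fix $\Gamma\ge1$ such that $\Gamma^{-1}\le|f_j'|\le\Gamma$ on $D_j'$. From now on $\delta<1/(8\Gamma)$. If $T\subset D_j'$ is an open interval with $|T|\le2\delta$, then $f_j$ maps it diffeomorphically onto an interval, and we put
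\[
\sigma_{j,T}(y)=\log\frac{|f_j'(y)|\,\rho_T(y)}{\rho_{f_j(T)}(f_j(y))} .
\]
The second derivatives enter the argument only through the next lemma.

\begin{Lem}\label{l:W}
The functions $\sigma_{j,T}$ are locally absolutely continuous and tend to $0$ at both endpoints of $T$. There are functions $W_\delta\ge0$ such that $|\sigma_{j,T}'|\le W_\delta$ almost everywhere on $T$ for all $j$ and $T$ as above, and $\|W_\delta\|_q\to0$ as $\delta\to0$.
\end{Lem}

\begin{proof}
Write $f=f_j$, $T=(a,b)$ and $f[u,v]=(f(v)-f(u))/(v-u)$. Then
\[
\sigma_{j,T}(y)=\log\frac{f'(y)\,f[a,b]}{f[a,y]\,f[y,b]},
\]
which gives the first assertion. Differentiating, we obtain
\[
\sigma_{j,T}'(y)=\frac{f''(y)}{f'(y)}-\frac{\int_a^y(u-a)f''(u)\,du}{(y-a)^2f[a,y]}-\frac{\int_y^b(b-u)f''(u)\,du}{(b-y)^2f[y,b]} .
\]
Let $W_\delta(y)$ be the supremum of the modulus of this expression over all $j$ and all allowed $T\ni y$, and $0$ if there are none. If $y$ is a Lebesgue point of $f''$, then each of the last two fractions tends to $f''(y)/(2f'(y))$ as $T$ shrinks to $y$. So $W_\delta\to0$ almost everywhere. Moreover, $W_\delta\le3\Gamma\max_jM(f_j''\one_{D_j'})$ almost everywhere, and this function is in $L^q$. We conclude by dominated convergence.
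\end{proof}

\emph{Choice of constants.} We choose $\delta$, $\eta$, $\eps$ and $\lambda$, in this order.

First take $\delta$ so small that $\|W_\delta\|_q\le\kappa/2$ and
\begin{equation}\label{eq:far}
\dist(P_{\ell_0},\partial D_j')>3\delta\quad\text{for all }j.
\end{equation}
Put $\ell_1=\delta/\Gamma$. Next take $0<\eta<\delta/(4\Gamma)$, let $\Omega$ be the $3\eta$-neighbourhood of the finite set $P_{\ell_1}$, and put
\[
W=W_\delta+\frac{2\Gamma}{\delta}\,\one_\Omega .
\]
We take $\eta$ so small that $\|W\|_q\le\kappa$.

We are free to decrease $\eps$, so we may assume that for every $x\in Z$:
\begin{enumerate}
\item[(i)] $|B\cap(x-\eta,x+\eta)|>\eps$;
\item[(ii)] if $\ell\in\{\ell_0,\ell_1\}$ and $x$ lies in an interval $T$ with $|T|\ge\ell$ and $|B\cap T|\le\eps$, then $\dist(x,P_\ell)<\eta$.
\end{enumerate}
Indeed, the left-hand side of~(i) is continuous and positive on $Z$. The function~\eqref{eq:sides} is continuous and positive on the compact set $\{x\in Z:\dist(x,P_\ell)\ge\eta\}$, which gives~(ii).

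Finally, put $\lambda=\eps/(2C_0)$.

\smallskip
\emph{Construction of the open set.} Let $O_0$ be the union of all $\lambda$-good intervals of length at most $2\delta$. Then $|A\setminus O_0|=0$. To see this, let $G_n$, for $n>1/\delta$, be the set of points $x$ such that $|B\cap I|\le\lambda|I|$ for all intervals $I$ of length at most $1/n$ with endpoint $x$. Every density point of $A$ belongs to some $G_n$. All but countably many points of $G_n$ are accumulated by $G_n$ from both sides. Such a point lies in an open interval of length at most $1/n$ with endpoints in $G_n$, and this interval is $\lambda$-good.

Given $O_n$, let $O_{n+1}$ be the union of $O_n$ and of all the sets $f_j(V)$, where $V$ is a component of $O_n\cap D_j'$ that meets $K_j$. The set $O=\bigcup_nO_n$ is open, and $f_j(O\cap K_j)\subset O$. It remains to prove that
\begin{equation}\label{eq:goal}
|O_n\cap B|\le\eps
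\end{equation}
for every $n$. We show by induction the following statement.
\begin{quote}
$(*_n)$ Every $z\in O_n\cap Z$ is the last point of a $W$-chain that starts with a $\lambda$-good interval, and all of whose intervals lie in $O_n$ and have length at most $2\delta$.
\end{quote}

Note first that $(*_n)$ implies~\eqref{eq:goal} for the same $n$. By Proposition~\ref{p:chain}, a compact subset of $O_n\cap B\cap Z$ is covered by finitely many open intervals $I$ with $|B\cap I|\le C_0\lambda|I|$. A minimal subcover has multiplicity at most two. So this compact set has measure at most $2C_0\lambda=\eps$.

The statement $(*_0)$ holds with chains that consist of one interval. Assume $(*_n)$, and hence~\eqref{eq:goal}. Let $z\in Z\cap O_{n+1}\setminus O_n$. Then $z=f(x)$, where $f=f_j$ and $x$ lies in a component $V$ of $O_n\cap D_j'$ that meets $K_j$. By~\eqref{eq:Z}, $x\in Z$. Take the chain given by $(*_n)$ for $x$. Let $(T,x)$ be its last term, with radius $\rho$ and associated interval $Q$.

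We claim that $T\subset V$. Otherwise, as $T\subset O_n$, the interval $T$ contains an endpoint $x'$ of $V$ that belongs to $\partial D_j'$. Then $|V|\ge\ell_0$, and $|V\cap B|\le\eps$ by~\eqref{eq:goal}. By~(ii), $\dist(x',P_{\ell_0})<2\delta+\eta$, which contradicts~\eqref{eq:far}.

We extend the chain by the pointed interval $(T',z)$, where
\[
T'=f(T)\cap(z-\delta,z+\delta)\subset O_{n+1},
\]
and by the map $g=f|_{T\cap Q}$. Let $a$ be an endpoint of $T$ nearest to $x$. By~(i) and~\eqref{eq:goal}, $\rho\le|x-a|<\eta$. So $f$ maps $\overline T\cap Q$ into the $\delta/2$-neighbourhood of $z$. In particular $g$ takes values in $T'$, and $a'=f(a)$ is an endpoint of $T'$. Condition~(a) of Definition~\ref{d:chain} holds because $z\notin O_n$, and~(b) is clear.

If $T'=f(T)$, then~(c) follows from Lemma~\ref{l:W}. Suppose that $T'\ne f(T)$. Then $|T|\ge\ell_1$, so $\dist(x,P_{\ell_1})<\eta$ by~(ii), and $Q\subset\Omega$. Choosing the orientation near $z$, write $f(T)=(a',b'')$ and $T'=(a',b')$ with $b'=z+\delta<b''$. The function in~(c) equals $\sigma_{j,T}+\tilde\sigma\circ f$, where
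\[
\tilde\sigma(u)=\log\frac{\rho_{f(T)}(u)}{\rho_{T'}(u)}=\log\frac{(b''-u)(b'-a')}{(b'-u)(b''-a')} .
\]
Here $\tilde\sigma(a')=0$, and $0\le\tilde\sigma'(u)\le1/(b'-u)\le2/\delta$ for $|u-z|\le\delta/2$. So the function in~(c) tends to $0$ at $a$, and on $T\cap Q$ the modulus of its derivative is at most $W_\delta+2\Gamma/\delta=W$. This proves $(*_{n+1})$, and with it Theorem~\ref{th:local}.\qed

\section{Proofs of Theorems~\ref{th:main}, \ref{th:hit} and~\ref{th:stat}}\label{s:rds}

The forward dynamics provides the open set, and the inverse dynamics provides the compact one.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $X=[0,1]$, identify it with a closed arc of $\Sc$ and extend each $f_j$ to an admissible diffeomorphism of $\Sc$. The sets $A$ and $X$ are invariant for the extended maps, so it suffices to intersect with $X$ the sets found on the circle. Thus we may assume that $X=\Sc$.

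Theorem~\ref{th:local} with $D_j=K_j=\Sc$ gives an open invariant set $O$ with $|A\setminus O|=0$ and $|O\setminus A|\le\eps/3$.

Each $f_j$ is a covering map. Cover $\Sc$ by two closed arcs, and consider all the inverse branches of all the $f_j$ over slightly larger open arcs. These branches send points of $B=\Sc\setminus A$ to points of $B$. Theorem~\ref{th:local}, applied to them and to the set $B$, gives an open set $O'$ such that $f_j^{-1}(O')\subset O'$ for all $j$, $|B\setminus O'|=0$ and $|O'\setminus B|\le\eps/3$. The set $K=\Sc\setminus O'$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hit}]
The set $A=\{x:\Orb(x)\cap E=\emptyset\}$ is measurable, invariant and disjoint from $E$. Take compact invariant sets $K^{(n)}$ with $|K^{(n)}\setminus A|=0$ and $|A\setminus K^{(n)}|\to0$. The set $E_0=E\cap\bigcup_nK^{(n)}$ is null. Almost every $x\in A$ lies in some $K^{(n)}$, and then $\overline{\Orb(x)}\subset K^{(n)}$ does not meet $E\setminus E_0$. This is the first assertion.

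For the second one, note that $E\setminus E_0\ne\emptyset$ and that $\overline{\Orb(x)}=\Lambda$ for every $x\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stat}]
Assume that $\nu$ is not singular. Let $S$ be a null Borel set that carries its singular part, and let $\varphi$ be a Borel density of its absolutely continuous part. Put $A'=\{\varphi>0\}\setminus S$ and $R=X\setminus(A'\cup S)$.

Since $\nu(R)=0$, stationarity gives $\nu(f_j^{-1}R)=0$, and so $|A'\cap f_j^{-1}R|=0$. Preimages of null sets are null, hence $f_j(x)\in A'$ for almost every $x\in A'$. It follows that the invariant Borel set $A=\{x:\Orb(x)\subset A'\}$ has full Lebesgue measure in $A'$. As $\nu(A)>0$, ergodicity gives $\nu(X\setminus A)=0$. Thus $\nu$ is absolutely continuous.

By Theorem~\ref{th:main} there is a compact invariant set $K$ with $|K|>0$ and $|K\setminus A|=0$. Then $\nu(K)>0$, so $\supp\nu\subset K$ by ergodicity. Hence $\varphi>0$ almost everywhere on $\supp\nu$.
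\end{proof}

\section{An example on the line}\label{s:line}

The classification of~\cite{Gor} requires no regularity at the ends of the line. For our results some regularity there is necessary, because the translates of one map can encode infinitely many unrelated maps.

Let $I_0=[1/4,3/4]$. Choose non-degenerate closed intervals $I_n\subset I_0$, $n\ge1$, of total length less than $1/4$, such that every open subinterval of $I_0$ contains one of them. Let $g$ be a $C^\infty$ diffeomorphism of $\bbR$ that is the identity on $(-\infty,1]$ and near every integer, and that maps $I_0+n$ onto $I_n+n$ for each $n\ge1$. Consider the RDS generated by $x\mapsto x\pm1$ and $g$.

The closed set $\Lambda=I_0+\bbZ$ is invariant, and the orbit of each of its points is dense in it. The set $A=\bigcup_{n\ge1}I_n+\bbZ$ is invariant too, and both $A$ and $\Lambda\setminus A$ have positive measure. So the conclusions of Theorems~\ref{th:main} and~\ref{th:hit} fail, even with closed sets in place of compact ones.

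\section{Proof of Theorem~\ref{th:fol}}\label{s:fol}

We use the standard description of the holonomy (see~\cite[Chapters 1 and 2]{CaC}). Take two finite regular foliated atlases, the charts of the first being relatively compact restrictions of those of the second. Their transversals $Y\subset Y'$ are finite disjoint unions of open intervals, which we place in $\Sc$. The transverse coordinate changes of the second atlas are injective admissible maps $f_j\colon D_j\to Y'$, $j=1,\dots,k$, with $D_j\subset Y'$. Those of the first atlas are their restrictions to open sets $Y_j\subset Y$ with $\overline{Y_j}\subset D_j$. The family $f_j|_{Y_j}$ is closed under inversion, and its orbits are the traces of the leaves on $Y$. Saturated sets are measured by their traces on $Y$.

\smallskip
\emph{Item~\ref{i:dec}.} Let $\cA$ be a measurable saturated set. Apply Theorem~\ref{th:local} to its trace on $Y'$, with $K_j=\overline{Y_j}$. The set $O\cap Y$ is invariant under all the maps $f_j|_{Y_j}$. So it is the trace of an open saturated set, which approximates $\cA$ from outside. Passing to complements, we get closed saturated sets that approximate $\cA$ from inside.

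Let $u$ be a measurable function that is constant on leaves. For each rational $r$ the set $\{u>r\}$ agrees, up to a null set, with a countable union $F_r$ of closed saturated sets. The function $x\mapsto\sup\{r:x\in F_r\}$ equals $u$ almost everywhere. Two leaves with the same closure lie in the same closed saturated sets, so this function takes the same value on them.

\smallskip
\emph{Item~\ref{i:bd}.} Let $\cU$ be a connected open saturated set. A \emph{gap} is a component of $\cU\cap Y'$ that meets $Y$. Fix $\delta>0$ smaller than all the distances $\dist(Y_j,\Sc\setminus D_j)$, and call a gap \emph{short} if its length is less than $\delta$. All but finitely many gaps are short. The next lemma is a weak form of Dippolito's decomposition~\cite{Dip}; we include the proof.

\begin{Lem}\label{l:gaps}
The short gaps have only finitely many different saturations.
\end{Lem}

\begin{proof}
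Join two gaps $G,G'$ by an edge if $f_j(G\cap Y_j)$ meets $G'$ for some $j$. This graph is connected. Indeed, the unions of the plaques of the first atlas through the sets $G\cap Y$ form an open cover of the connected set $\cU$, and two of them can meet only if the gaps are adjacent.

If a short gap $G$ meets $Y_j$, then $\overline G\subset D_j$ and the endpoints of $G$ are not in $\cU$. So $f_j(G)$ is a gap. Hence every neighbour of a short gap $G$ has the form $f_j(G)$, and has the same saturation as $G$. Since the $f_j$ are injective, each gap has at most $k$ short neighbours. Therefore the graph splits into finitely many components when we remove the gaps that are not short. The saturation is constant on each of these components.
\end{proof}

Suppose that the closed saturated set $\cA=\partial\cU$ has positive measure. Let $\cO$ be any open saturated set that contains almost all of $\cA$. Then $\cO\cap Y$ contains a point $x$ of $\cA\cap Y$ that is accumulated by $\cA\cap Y$ from both sides. As $x\in\overline\cU$, every neighbourhood of $x$ in $Y$ contains a whole short gap. So $\cO$ contains one of the finitely many saturations from Lemma~\ref{l:gaps}. These have positive measure and are disjoint from $\cA$. Thus the measure of $\cO\setminus\cA$ has a positive lower bound independent of $\cO$, which contradicts item~\ref{i:dec}.

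\smallskip
\emph{Item~\ref{i:erg}.} Let $\cA\subset\overline L$ be a saturated set of positive measure. By item~\ref{i:dec} there is a closed saturated set $\cK$ of positive measure such that $\cK\setminus\cA$ is null. Intersecting it with $\overline L$, we may assume that $\cK\subset\overline L$.

Suppose that $L\not\subset\cK$. Then $L$ lies in a component $\cU$ of the complement of $\cK$, and this component is open and saturated. We get $\cK\subset\overline L\setminus\cU\subset\partial\cU$, which contradicts item~\ref{i:bd}. Hence $\cK=\overline L$, and $\cA$ has full measure in $\overline L$.

\smallskip
Finally, finitely many admissible circle diffeomorphisms define, by suspension over a closed surface of large genus, an admissible foliation whose leaves correspond to the orbits of the group they generate. For diffeomorphisms of $[0,1]$ we first extend the generators to the circle. Item~\ref{i:erg}, applied to the leaf of a point with dense orbit, gives the last assertion of Theorem~\ref{th:fol}.\qed

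\begin{thebibliography}{99}

\bibitem{Alv} {\sc S.~Alvarez, D.~Filimonov, V.~Kleptsyn, D.~Malicet, C.~Meni\~no Cot\'on, A.~Navas, M.~Triestino}, Groups with infinitely many ends acting analytically on the circle, \emph{J. Topol.} \textbf{12} (2019).

\bibitem{BFMS} {\sc P.~G.~Barrientos, A.~Fakhari, D.~Malicet, A.~Sarizadeh}, Expanding actions: minimality and ergodicity, arXiv:1307.6054.

\bibitem{Bis} {\sc E.~Bishop}, An upcrossing inequality with applications, \emph{Michigan Math. J.} \textbf{13} (1966), 1--13.

\bibitem{BBS} {\sc S.~Brofferio, D.~Buraczewski, T.~Szarek}, On uniqueness of invariant measures for random walks on $\mathrm{Homeo}^+(\bbR)$, arXiv:2008.01185.

\bibitem{CaC} {\sc A.~Candel, L.~Conlon}, \emph{Foliations I}, Graduate Studies in Mathematics 23, AMS, 2000.

\bibitem{CC} {\sc J.~Cantwell, L.~Conlon}, Foliations and subshifts, \emph{T\^ohoku Math. J.} \textbf{40} (1988), 165--187.

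\bibitem{Cz} {\sc K.~Czudek}, Ergodicity of $C^2$ minimal actions of Thompson group $T$ on the circle, arXiv:2605.21761.

\bibitem{DKN1} {\sc B.~Deroin, V.~Kleptsyn, A.~Navas}, On the question of ergodicity for minimal group actions on the circle, \emph{Mosc. Math. J.} \textbf{9} (2009), 263--303.

\bibitem{DKN2} {\sc B.~Deroin, V.~Kleptsyn, A.~Navas}, On the ergodic theory of free group actions by real-analytic circle diffeomorphisms, \emph{Invent. Math.} \textbf{212} (2018), 731--779.

\bibitem{DKNP} {\sc B.~Deroin, V.~Kleptsyn, A.~Navas, K.~Parwani}, Symmetric random walks on $\mathrm{Homeo}^+(\bbR)$, \emph{Ann. Probab.} \textbf{41} (2013), 2066--2089.

\bibitem{Dip} {\sc P.~Dippolito}, Codimension one foliations of closed manifolds, \emph{Ann. of Math.} \textbf{107} (1978), 403--453.

\bibitem{FK} {\sc D.~Filimonov, V.~Kleptsyn}, One-end finitely presented groups acting on the circle, \emph{Nonlinearity} \textbf{27} (2014).

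\bibitem{Gor} {\sc A.~Gordenko}, Random dynamical systems on a real line, arXiv:2009.14686.

\bibitem{HJX} {\sc W.~He, Y.~Jiao, D.~Xu}, Dimension theory of group actions by circle diffeomorphisms I: Stationary measures, arXiv:2610.13254.

\bibitem{Her} {\sc M.~Herman}, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} \textbf{49} (1979), 5--233.

\bibitem{KH} {\sc A.~Katok, B.~Hasselblatt}, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{KO} {\sc Y.~Katznelson, D.~Ornstein}, The absolute continuity of the conjugation of certain diffeomorphisms of the circle, \emph{Ergodic Theory Dynam. Systems} \textbf{9} (1989), 681--690.

\bibitem{Mal} {\sc D.~Malicet}, Random walks on $\mathrm{Homeo}(S^1)$, \emph{Comm. Math. Phys.} \textbf{356} (2017), 1083--1116.

\bibitem{MS} {\sc R.~D.~Mauldin, K.~Simon}, The equivalence of some Bernoulli convolutions to Lebesgue measure, \emph{Proc. Amer. Math. Soc.} \textbf{126} (1998), 2733--2736.

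\bibitem{dMvS} {\sc W.~de Melo, S.~van Strien}, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{Nav} {\sc A.~Navas}, Group actions on 1-manifolds: a list of very concrete open questions, arXiv:1712.06462.

\bibitem{OR} {\sc F.~Oliveira, L.~F.~C.~da Rocha}, Minimal non-ergodic $C^1$-diffeomorphisms of the circle, \emph{Ergodic Theory Dynam. Systems} \textbf{21} (2001), 1843--1854.

\bibitem{PSS} {\sc Y.~Peres, W.~Schlag, B.~Solomyak}, Sixty years of Bernoulli convolutions, in: \emph{Fractal geometry and stochastics II}, Birkh\"auser, 2000, 39--65.

\bibitem{Sul} {\sc D.~Sullivan}, Conformal dynamical systems, in: \emph{Geometric dynamics}, Lecture Notes in Math. 1007, Springer, 1983, 725--752.

\end{thebibliography}
\end{document}
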